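\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Novikov--Shubin invariants of aspherical manifolds]
{Novikov--Shubin invariants\\ of aspherical manifolds:\\ irrationality and vanishing}
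\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lott and L\"uck conjectured that the Novikov--Shubin invariants of compact manifolds are positive and rational. The known counterexamples come from group ring elements, and are not aspherical. We show that both assertions fail for aspherical manifolds too. We compute, in all degrees, the invariants of the polycyclic groups $\Z^n\rtimes\Z^r$ with semisimple non-degenerate action, in terms of the slices of a simplex. This yields closed solvmanifolds of dimension $5$ whose second invariant is transcendental, as well as the exact value for the geometry $\mathrm{Sol}$. We also construct a compact aspherical manifold with boundary, one of whose invariants is zero.

\vspace*{2mm}\noindent{2020 Mathematics Subject Classification:} 58J50, 20J06, 22E25, 20F65.

\vspace*{2mm}\noindent{Keywords and phrases:} Novikov--Shubin invariant, $L^2$-cohomology, solvable Lie group, aspherical manifold, persistent cohomology.
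\end{abstract}

\maketitle

\tableofcontents

\setlength{\parskip}{\medskipamount}

\section*{Introduction}

\subsection*{Overview}
Let $M$ be a closed Riemannian manifold with fundamental group $\Gamma$. Consider the operator $d^*d$ on the square integrable $(p-1)$-forms of the universal cover, and let $F_p(\eps)$ be the $\Gamma$-trace of its spectral projection for the interval $(0,\eps^2]$. The $p$-th \emph{Novikov--Shubin invariant} \cite{NS} of $M$ is
$$\alpha_p=\liminf_{\eps\to0}\frac{\log F_p(\eps)}{\log\eps}\in[0,+\infty].$$
It measures how far the $L^2$-cohomology in degree $p$ is from being Hausdorff. The normalization is that of \cite[Chapter 2]{Lu}; for the $n$-torus one has $\alpha_p=n$ when $1\leqslant p\leqslant n$. These numbers are homotopy invariants \cite{GS}, and they admit a cellular definition which makes sense for every finite complex \cite[Theorems 2.55 and 2.68]{Lu}. For an aspherical complex they depend only on the fundamental group, and we write $\alpha_p(\Gamma)$.

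By results of Varopoulos and Gromov, $\alpha_1$ is an integer or is infinite. In higher degrees, computations are available for locally symmetric spaces \cite{Lo,LM,Ol}, for some nilmanifolds \cite{Lo,Ru}, and for most geometric $3$-manifolds \cite{LL}. All the finite values found in these works are positive rational numbers. Lott and L\"uck conjectured that this holds for every compact manifold, possibly with boundary; see \cite[\S7]{LL} and \cite[Conjecture 2.82]{Lu}.

In this generality the conjecture is false. Grabowski \cite{Gr} found integral group ring elements whose invariant is zero, and Kotowski and Vir\'ag \cite{KV} found such elements over the lattices of $\mathrm{Sol}$. We understand that irrational values over lamplighter groups were obtained in unpublished work of Grabowski and Vir\'ag. To turn a group ring element into a space, one attaches a cell along a sphere of high dimension, and this creates higher homotopy groups. These examples therefore give no information on the numbers $\alpha_p(\Gamma)$. To the best of our knowledge, both halves of the conjecture have remained open for \emph{aspherical} manifolds.

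In this paper we disprove both of them. Our main result is an exact formula for a class of solvmanifolds, which shows that rationality fails even for closed locally homogeneous manifolds.

\subsection*{A family of solvmanifolds}
Let $r\geqslant1$, and let $\Z^r$ act on $\Z^n$ by matrices that are diagonalizable over $\C$. Let $\chi_1,\dots,\chi_n:\Z^r\to\C^*$ be the joint eigenvalues, repeated with multiplicity. The \emph{weights} of the action are the linear forms $\varpi_i\in(\R^r)^*$ that extend $\log|\chi_i|$. Their sum is zero. We denote by $\mathcal G^{r,n}$ the set of the groups $\Gamma=\Z^n\rtimes\Z^r$ whose weights span $(\R^r)^*$. Such a group is the fundamental group of a closed aspherical manifold of dimension $n+r$, namely a torus bundle over a torus.

Let $E\subset\R^n$ be the image of $\varpi=(\varpi_1,\dots,\varpi_n)$. It is an $r$-dimensional subspace, parallel to the simplex
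$$\Delta=\{z\in\R^n: z_i\geqslant0,\ z_1+\dots+z_n=1\}.$$
A \emph{slice} is a non-empty intersection $\Pi$ of $\Delta$ with a translate of $E$. To a slice we attach the increasing family of simplicial complexes
$$K_s(\Pi)=\Bigl\{I\subset\{1,\dots,n\}:\ \min_{z\in\Pi}\,\sum_{i\in I}z_i<s\Bigr\},\qquad s>0.$$
Its \emph{depth} $\ell_p(\Pi)$ is the infimum of the numbers $\ell\geqslant0$ such that the restriction map in reduced cohomology
$$\widetilde H^{p-2}\bigl(K_{s+\ell}(\Pi);\C\bigr)\longrightarrow\widetilde H^{p-2}\bigl(K_s(\Pi);\C\bigr)$$
is zero for every $s>0$. In the language of persistent cohomology, this is the length of the longest bar in degree $p-2$.

\begin{maintheorem}\label{thmA}
Let $\Gamma\in\mathcal G^{r,n}$ and $p\geqslant1$. Then
$$\frac1{\alpha_p(\Gamma)}=\max_\Pi\ \ell_p(\Pi),$$
where $\Pi$ runs over the slices. Moreover the lower limit which defines $\alpha_p(\Gamma)$ is a limit.
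\end{maintheorem}

Suppose for instance that $r=n-1$, as for the cusp sections of Hilbert modular varieties. The only slice is $\Delta$. The complex $K_s(\Delta)$ is a sphere of dimension $n-2$ for $s\leqslant1$, and a simplex for $s>1$. Hence $\alpha_n(\Gamma)=1$, and the other invariants are infinite. In particular $\alpha_2=1$ for the geometry $\mathrm{Sol}$, where \cite{LL} gives the inequality $\alpha_2\geqslant1$.

\subsection*{Mapping tori}
When $r=1$ and $p=2$, the maximum can be computed by hand.

\begin{maintheorem}\label{thmB}
Let $A\in\mathrm{GL}_n(\Z)$ be diagonalizable over $\C$. Let $\lambda_1,\dots,\lambda_n$ be the logarithms of the moduli of its eigenvalues, and assume that they are not all zero. Set $m=\min\{\max_i\lambda_i,\,-\min_i\lambda_i\}$. Then
$$\alpha_2(\Z^n\rtimes_A\Z)=\frac n2+\frac12\,\min_{\theta\geqslant1/m}\ \sum_{i=1}^n\bigl|\,\theta|\lambda_i|-1\bigr|.$$
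\end{maintheorem}

For example, the mapping torus of the automorphism
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\oplus\left(\begin{smallmatrix}3&2\\1&1\end{smallmatrix}\right)$
of the $4$-torus satisfies
$$\alpha_2=3-\frac{\log\frac{3+\sqrt5}2}{\log(2+\sqrt3)}=2.2692\dots$$
This leads to the failure of rationality:

\begin{maincorollary}\label{corC}
In every dimension at least $5$, there is a closed aspherical manifold, with polycyclic fundamental group, whose second Novikov--Shubin invariant is transcendental. In dimension $5$, a dense subset of $[2,3]$ consists of such transcendental values.
\end{maincorollary}

\subsection*{An invariant equal to zero}
Depths are at most $1$, so the invariants in Theorem \ref{thmA} are at least $1$. To contradict positivity we use a non-solvable extension of a lattice of $\mathrm{Sol}$.

\begin{maintheorem}\label{thmD}
There is a group $\Gamma$ with a finite classifying space such that $\alpha_6(\Gamma)=0$. Hence there is a compact aspherical manifold with boundary whose sixth Novikov--Shubin invariant is zero.
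\end{maintheorem}

We do not know whether a \emph{closed} aspherical manifold can have an invariant equal to zero.

\subsection*{About the proofs}
The starting point is an idea of Bourdon and R\'emy \cite[\S5.3]{BR}, who determine critical exponents for the second $L^p$-cohomology of some non-unimodular groups $\R^2\ltimes\R^3$. They split the differential of a function according to the weights. The two pieces provide two primitives of the same $2$-form, which are small at opposite ends of a one-parameter group. Optimizing the resulting exponential rates produces a ratio of weights.

Our groups are unimodular, and the same splitting produces small eigenvalues. Consider $\mathrm{Sol}$, with the metric $dt^2+e^{-2t}dx_1^2+e^{2t}dx_2^2$, and the function $u=e^{\sqrt{-1}\,\eta(x_1+x_2)}$ with $\eta>0$ small. Write $du=\theta_1+\theta_2$, where $\theta_j$ is a multiple of $dx_j$. The form $d\theta_1=-d\theta_2$ has size $\eta^2$. Each of its primitives $\theta_1$ and $-\theta_2$ has size $\eta^2$ at one end of the interval $|t|\leqslant\log(1/\eta)$, and size $1$ at the other end. No primitive is small at both ends, so $d$ has a singular value of order about $\eta^2$.

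We show that, in every degree, this mechanism accounts for the whole exponent. After a Fourier transform along $\R^n$, the interval above becomes a polytope, which is a dilated slice. The de Rham complex at a given frequency is equivalent to the cochain complex of a simplex, in which each face is given the largest norm that the corresponding form takes on the polytope. The equivalence costs only a power of the size of the polytope, while singular values and Plancherel measure are exponential in this size.

Several other ingredients have earlier sources. The Fourier decomposition was used for the cusps of Hilbert modular varieties by Atiyah, Donnelly and Singer \cite{ADS}. Pansu \cite{Pa} used weights to exhibit non-Hausdorff cohomology for groups $\R\ltimes\R^n$. The link between bar lengths and singular values appears in \cite{UZ}, and in \cite{LNV} for Witten Laplacians.

The proof of Theorem \ref{thmD} is independent. It inserts the element of Kotowski and Vir\'ag into the classifying space of a graph-wreath product \cite{KM}, by a device close to the computation of the $\ell^2$-Betti numbers of Artin groups by Davis and Leary \cite{DL}.

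\begin{remark}
For $\Gamma\in\mathcal G^{r,n}$, Theorem \ref{thmA} gives $\alpha_p(\Gamma)=+\infty$ when $p>n$. The Hodge star gives $\alpha_p=\alpha_{n+r+1-p}$. Thus $\alpha_p(\Gamma)$ can be finite only for $r<p\leqslant n$.
\end{remark}

\begin{remark}
The invariant $\alpha_2$ of any finite complex depends only on its fundamental group \cite[Theorem 2.55]{Lu}. So \emph{every} compact manifold whose fundamental group is one of those in Corollary \ref{corC} violates the rationality conjecture.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{s-hilbert} contains a quantitative form of homotopy invariance. Section \ref{s-simplex} relates depth to singular values. Theorem \ref{thmA} is proved in Section \ref{s-solv}. In Section \ref{s-tori} we deduce Theorem \ref{thmB} and Corollary \ref{corC}. Section \ref{s-zero} is devoted to Theorem \ref{thmD}.

\section{Hilbert complexes and small singular values}\label{s-hilbert}

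This section fixes some terminology, and records the homotopy invariance argument of \cite{GS} with explicit constants.

A \emph{Hilbert complex} $\mathcal A$ is a finite sequence of Hilbert spaces $\mathcal A^p$, with closed densely defined operators $d:\mathcal A^{p-1}\to\mathcal A^p$, such that the image of each one lies in the kernel of the next one. We denote by $N_p(\mathcal A,\eps)$ the rank of the spectral projection of $d^*d$ on $\mathcal A^{p-1}$ for the interval $(0,\eps^2]$. Chain maps and homotopies are bounded operators that preserve the domains of the differentials.

\begin{definition}
Let $R\geqslant1$. Two Hilbert complexes $\mathcal A$ and $\mathcal B$ are \emph{$R$-equivalent} if there are chain maps $\phi:\mathcal A\to\mathcal B$ and $\psi:\mathcal B\to\mathcal A$, and homotopies from $\psi\phi$ and $\phi\psi$ to the identity, all four of norm at most $R$.
\end{definition}

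The composition of an $R$-equivalence and of an $R'$-equivalence is a $2(RR')^2$-equivalence.

\begin{lemma}\label{l-homotopy}
If $\mathcal A$ and $\mathcal B$ are $R$-equivalent and $\eps\leqslant1/(2R)$, then
$$N_p(\mathcal A,\eps)\leqslant N_p(\mathcal B,2R^2\eps).$$
\end{lemma}

\begin{proof}
Let $U\subset\mathcal A^{p-1}$ be the range of the spectral projection. Every $u\in U$ is orthogonal to $\Ker d$ and satisfies $\|du\|\leqslant\eps\|u\|$. Let $u'$ be the orthogonal projection of $\phi u$ to $(\Ker d)^\perp$. Write $u=\psi\phi u+dhu+hdu$, where $h$ is the homotopy. The vectors $dhu$ and $\psi(\phi u-u')$ are closed. Taking the scalar product with $u$, we obtain
$$\|u\|\leqslant R\|u'\|+R\eps\|u\|,$$
hence $\|u\|\leqslant2R\|u'\|$. So $u\mapsto u'$ is injective, and
$$\|du'\|=\|\phi du\|\leqslant2R^2\eps\|u'\|.$$
It follows that the spectral projection of $d^*d$ on $\mathcal B^{p-1}$ for $(0,(2R^2\eps)^2]$ is injective on $\{u':u\in U\}$.
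\end{proof}

\section{Weighted simplices}\label{s-simplex}

We study here the finite dimensional complexes to which the de Rham complex will be reduced.

\subsection{Depth}
Let $f$ be a real function on the subsets of $\{1,\dots,n\}$, non-decreasing for inclusion, with $f(\varnothing)=0$. Let $\Lambda$ be the complex exterior algebra on generators $e_1,\dots,e_n$, with its usual basis $(e_I)$. The differential
$$\kappa=(e_1+\dots+e_n)\wedge\,\cdot$$
makes $\Lambda$ an acyclic complex. We denote by $\Lambda(f)$ the Hilbert complex obtained by declaring the $e_I$ orthogonal, with $\|e_I\|=e^{-f(I)}$.

For $s\in\R$, the span $\Lambda_s$ of the $e_I$ with $f(I)\geqslant s$ is a subcomplex.

\begin{definition}
The \emph{depth} $\ell_p(f)$ is the infimum of the numbers $\ell\geqslant0$ such that, for every $s\in\R$, every cocycle of $\Lambda^p_{s+\ell}$ has a primitive in $\Lambda^{p-1}_s$.
\end{definition}

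For $s\leqslant0$ one has $\Lambda_s=\Lambda$. For $s>0$, the quotient $\Lambda/\Lambda_s$ is the augmented cochain complex of $K_s=\{I:f(I)<s\}$, with degrees shifted by one. Since $\Lambda$ is acyclic, we get natural isomorphisms
$$H^p(\Lambda_s)\simeq H^{p-1}(\Lambda/\Lambda_s)=\widetilde H^{p-2}(K_s;\C).$$
Therefore the depth of a slice $\Pi$, as defined in the introduction, is the depth of the function $I\mapsto\min_{z\in\Pi}\sum_{i\in I}z_i$.

One has $\ell_p(f)=0$ for $p>n$. Moreover, for $c>0$,
\begin{equation}\label{e-stability}
\ell_p(cf)=c\,\ell_p(f)\qquad\text{and}\qquad|\ell_p(f)-\ell_p(g)|\leqslant2\max|f-g|.
\end{equation}
Indeed, if $|f-g|\leqslant\eta$, then the subcomplex of level $s$ for either function contains the subcomplex of level $s+\eta$ for the other one.

\subsection{The least singular value}

\begin{proposition}\label{p-depth}
There is a constant $C$, depending only on $n$, such that for every $f$ and every $1\leqslant p\leqslant n$, the least non-zero singular value $\mu$ of $\kappa:\Lambda^{p-1}(f)\to\Lambda^p(f)$ satisfies
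$$C^{-1}e^{-\ell_p(f)}\leqslant\mu\leqslant Ce^{-\ell_p(f)}.$$
\end{proposition}

\begin{proof}
Set $\ell=\ell_p(f)$. The number $1/\mu$ is the least constant such that every cocycle $w\in\Lambda^p$ has a primitive of norm at most $\|w\|/\mu$.

Order the subsets of cardinality $p$ so that $f$ is non-decreasing. Let $(w_j)$ be the basis of the space of $p$-cocycles which is in reduced echelon form for this order, and let $J_j$ be the pivot of $w_j$. Then $w_j\in\Lambda_{f(J_j)}$. If $w=\sum c_jw_j$, then $c_j$ is the coordinate of $w$ on $e_{J_j}$. In particular the $w_j$ with $f(J_j)\geqslant s$ span the cocycles of $\Lambda^p_s$.

There are finitely many orders, so the $w_j$ belong to a finite set which depends only on $n$. There are also finitely many coordinate subspaces $V\subset\Lambda^{p-1}$. Hence there is $C_0=C_0(n)$ such that, for every $w_j$ and every $V$, one of the following holds:
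\begin{enumerate}
\item $w_j$ has a primitive in $V$ whose coordinates are bounded by $C_0$;
\item every primitive of $w_j$ has a coordinate of modulus at least $1/C_0$ on some $e_I\notin V$.
\end{enumerate}
For the second case, we use that two disjoint affine subspaces are at positive distance.

Each $w_j$ has a primitive in $\Lambda_{f(J_j)-\ell-1}$. By (1), it has a primitive $u_j$ with $\|u_j\|\leqslant Ce^{\ell}e^{-f(J_j)}$. For $w=\sum c_jw_j$ one has $|c_j|e^{-f(J_j)}\leqslant\|w\|$. So $\sum c_ju_j$ is a primitive of $w$ of norm at most $Ce^\ell\|w\|$. This is the lower bound on $\mu$.

Since $f$ is non-decreasing, $\|\kappa\|\leqslant n$. This gives the upper bound when $\ell\leqslant1$. If $\ell>1$, there are $s$ and $w_j\in\Lambda_{s+\ell-1}$ such that $w_j$ has no primitive in $\Lambda_s$. By (2), all its primitives have norm at least $e^{-s}/C_0$, whereas $\|w_j\|\leqslant Ce^{-s-\ell}$. The upper bound follows.
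\end{proof}

\section{The groups $\Gamma\in\mathcal G^{r,n}$}\label{s-solv}

We prove Theorem \ref{thmA}. Throughout the section $\Gamma\in\mathcal G^{r,n}$ is fixed. The letters $c$ and $C$ denote positive constants which depend only on $\Gamma$ and on the metric chosen below; they may change from line to line. Since the weights span $(\R^r)^*$ and have sum zero, one has $n>r\geqslant1$.

\subsection{Fourier decomposition}
The space $\R^n=\Z^n\otimes\R$ is a direct sum of invariant lines and planes, on which $\Z^r$ acts by similarities. Choose linear coordinates $x_1,\dots,x_n$ adapted to this decomposition, and equip $X=\R^r\times\R^n$ with the metric
$$dt^2+\sum_{j=1}^ne^{-2\varpi_j(t)}dx_j^2.$$
This is a left-invariant metric on a Lie group $\R^r\ltimes\R^n$, and its volume element is $dt\,dx$. The element $(v,k)\in\Z^n\rtimes\Z^r$ acts on $X$ by the isometry $(t,x)\mapsto(t+k,k\cdot x+v)$. The action is free and proper. If $D_0$ is a fundamental parallelepiped of the lattice $\Z^n$ and $U=[0,1)^r$, then $D=U\times D_0$ is a fundamental domain. We compute $F_p$ for the manifold $\Gamma\backslash X$, using complex-valued forms.

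The Fourier transform in $x$ decomposes the $L^2$ de Rham complex of $X$ as a direct integral over $\xi\in\R^n$. We may discard the frequencies with a zero coordinate. For the other ones, set
$$e_j=\sqrt{-1}\,\xi_j\,dx_j,\qquad y_j=2-\log|\xi_j|,\qquad z_j(t)=y_j-\varpi_j(t),$$
and $z_I=\sum_{j\in I}z_j$. The shift by $2$ is only for later convenience. At the point $t$, the forms $e_I$ are orthogonal and
$$|e_I|_t=e^{2|I|-z_I(t)}.$$
The fiber at $\xi$ of the direct integral is thus the Hilbert complex $\mathcal H_y$ of the sums $\omega=\sum_I\omega_I\wedge e_I$, where the $\omega_I$ are forms on $\R^r$, with
$$\|\omega\|^2=\sum_I\int_{\R^r}|\omega_I(t)|^2\,|e_I|_t^2\,dt\qquad\text{and}\qquad d=d_t+\kappa.$$
Here $d_t$ is the exterior differential of $\R^r$, and $d$ has its maximal domain.

Replacing $y$ by $y-\varpi(s)$ amounts to translating $t$ by $s$. So, up to isometry, $\mathcal H_y$ depends only on the class of $y$ in $\mathcal Y=\R^n/E$. The linear form
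$$L(y)=y_1+\dots+y_n$$
is well defined on $\mathcal Y$.

\begin{proposition}\label{p-plancherel}
For a suitable normalization of the Lebesgue measure on $\mathcal Y$, one has
$$F_p(\eps)=\int_{\mathcal Y}N_p(\mathcal H_y,\eps)\,e^{-L(y)}\,dy.$$
\end{proposition}

\begin{proof}
Let $P$ be the spectral projection which defines $F_p(\eps)$. It is the direct integral of the corresponding projections $P_y$ of the complexes $\mathcal H_y$. On each orthant, $d\xi$ is a constant multiple of $e^{-L(y)}dy$. By the Plancherel formula,
$$F_p(\eps)=\Tr(\mathbf 1_DP\mathbf 1_D)=c\int_{\R^n}\Tr(\mathbf 1_UP_y\mathbf 1_U)\,e^{-L(y)}\,dy.$$
We integrate first along the cosets of $E$, on which $L$ is constant:
$$\int_{\R^r}\Tr(\mathbf 1_UP_{y-\varpi(s)}\mathbf 1_U)\,ds=\int_{\R^r}\Tr(\mathbf 1_{U+s}P_y\mathbf 1_{U+s})\,ds=\Tr P_y.$$
The last trace is $N_p(\mathcal H_y,\eps)$.
\end{proof}

\subsection{Localization to a polytope}
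Given $y$, consider the convex sets
$$\Omega=\{t:z_j(t)>0\text{ for all }j\},\qquad\Omega_1=\{t:z_j(t)\geqslant1\text{ for all }j\}.$$
They are bounded, because $\sum_jz_j(t)=L(y)$ and $\varpi$ is injective. Let $\mathcal Y_1\subset\mathcal Y$ be the image of $[1,+\infty)^n$, that is, the set of the $y$ for which $\Omega_1\neq\varnothing$. For $y\in\mathcal Y_1$ one has $L(y)\geqslant2$, and $\Omega$ contains a ball of radius $c$ and has diameter at most $CL(y)$.

Let $\mathcal H_y(\Omega)$ be defined like $\mathcal H_y$, with $\Omega$ in place of $\R^r$, and again with the maximal domain. On $\Omega$ one has $|e_j|_t\leqslant e^2$, so $\kappa$ has norm at most $C$ on $\mathcal H_y(\Omega)$.

\begin{lemma}\label{l-local}
\begin{enumerate}
\item The complexes $\mathcal H_y$ and $\mathcal H_y(\Omega)$ are $C$-equivalent.
\item There is $\eps_0>0$ such that, for $\eps\leqslant\eps_0$, one has $N_p(\mathcal H_y,\eps)=0$ if $y\notin\mathcal Y_1$, and $N_p(\mathcal H_y,\eps)\leqslant CL(y)^r$ if $y\in\mathcal Y_1$.
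\end{enumerate}
\end{lemma}

\begin{proof}
(1). Set $q_j=|e_j|_t^2/\sum_l|e_l|_t^2$. These functions of $t$ satisfy $\sum q_j=1$ and $|dq_j|\leqslant Cq_j$. Let $\iota$ be the antiderivation, linear over functions, which kills the forms coming from $\R^r$ and sends $e_j$ to $q_j$. Its pointwise norm is $|\iota|=(\sum_l|e_l|^2_t)^{-1/2}$, and $\kappa\iota+\iota\kappa=1$. Hence
$$d\iota+\iota d=1+\nu,\qquad\text{where}\quad\nu=d_t\iota+\iota d_t.$$
The operator $\nu$ has order zero, and $|\nu|\leqslant C|\iota|$ by the bound on $dq_j$. It commutes with $d$, since $d\iota+\iota d$ does. It raises the degree in $t$ by one, so $\nu^{r+1}=0$. Therefore $h_0=\iota(1+\nu)^{-1}$ is an operator of order zero such that $dh_0+h_0d=1$. At the points where some $z_j$ is at most $2$, one has $|\iota|\leqslant1$, and so $|h_0|\leqslant C$.

Fix a smooth function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. Set $\chi=\prod_j\beta(z_j)$ and $h=(1-\chi)h_0$. Then
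$$\Theta:=1-dh-hd=\chi+d\chi\wedge h_0.$$
Both $h$ and $\Theta$ have order zero and are bounded by $C$. The chain map $\Theta$ is supported in the compact subset $\Omega_1$ of $\Omega$, so it defines a chain map $\mathcal H_y(\Omega)\to\mathcal H_y$. It is a homotopy inverse of the restriction, both homotopies being given by $h$.

(2). Let $u$ be in the range of the spectral projection. As in Lemma \ref{l-homotopy}, the identity $u=\Theta u+dhu+hdu$ gives $\|u\|\leqslant\|\Theta u\|+C\eps\|u\|$. So $\|u\|\leqslant2\|\Theta u\|$ if $\eps_0$ is small enough. When $y\notin\mathcal Y_1$, one has $\Theta=0$, hence $u=0$.

Suppose that $y\in\mathcal Y_1$, and set $\chi_1=\prod_j\beta(2z_j)$. This function is compactly supported in $\Omega$ and equals $1$ on $\Omega_1$. Thus $\|u\|\leqslant C\|\chi_1u\|$. Express forms in the orthonormal frame given by the $dt_J\wedge e_I/|e_I|_t$. In this frame, $d+d^*$ is the Euclidean operator $d_t+d_t^*$, plus a term of order zero which is bounded by $C$ on $\Omega$. We have $\|du\|\leqslant\eps\|u\|$, and $d^*u=0$ because $u$ is orthogonal to $\Ker d$. Hence the coefficients of $\chi_1u$ satisfy
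$$\|\nabla(\chi_1u)\|=\|(d_t+d_t^*)(\chi_1u)\|\leqslant C\|u\|\leqslant C\|\chi_1u\|.$$
The map $u\mapsto\chi_1u$ is injective, and $\chi_1u$ is supported in a cube of side $CL(y)$. The Dirichlet Laplacian of this cube has $O(L(y)^r)$ eigenvalues below any fixed bound. The min-max principle concludes the proof.
\end{proof}

\subsection{Reduction to a weighted simplex}
Let $\mathcal Y_0\subset\mathcal Y$ be the image of $[0,+\infty)^n$. For $y\in\mathcal Y_0$, define
$$f_y(I)=\min\Bigl\{\sum_{i\in I}z_i:\ z\in(y+E)\cap[0,+\infty)^n\Bigr\}.$$
If $y\in\mathcal Y_1$, this is the minimum of the function $z_I$ on $\overline\Omega$.

\begin{proposition}\label{p-reduction}
For $y\in\mathcal Y_1$, the complexes $\mathcal H_y$ and $\Lambda(f_y)$ are $L(y)^C$-equivalent.
\end{proposition}

\begin{proof}
Write $L=L(y)$. Since $L\geqslant2$, constant factors can be absorbed in $L^C$. By Lemma \ref{l-local}(1), we may work with $\mathcal H_y(\Omega)$.

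\emph{Step 1.} We contract each component towards the place where its weight is largest. Let $t_I\in\overline\Omega$ be a point where $z_I$ is minimal. Take a ball of radius $c$ in $\Omega$, and let $B_I\subset\Omega$ be its image under the homothety of center $t_I$ and ratio $1/L$. Since $0\leqslant z_I\leqslant L$ on $\overline\Omega$, we have
\begin{equation}\label{e-ball}
z_I\leqslant f_y(I)+1\ \text{ on }B_I,\qquad\vol(B_I)\geqslant cL^{-r},\qquad\vol(\Omega)\leqslant CL^r.
\end{equation}
As in \cite{IL}, let $T_I$ be the average, over $b\in B_I$, of the homotopy operator of the Poincar\'e lemma centered at $b$. It kills functions, and for a form $\omega$ of degree $k\geqslant1$ on $\Omega$ it is given by
$$(T_I\omega)(t)=\frac1{\vol(B_I)}\int_{B_I}\int_0^1(1-s)^{k-1}\,\iota_{t-b}\,\omega\bigl(t+s(b-t)\bigr)\,ds\,db.$$
Let $\Av_I$ send a function to its mean value on $B_I$, and a form of positive degree to zero. On smooth forms one has
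\begin{equation}\label{e-poincare}
d_tT_I+T_Id_t=1-\Av_I.
\end{equation}

The function $z_I$ is affine. By \eqref{e-ball}, it is at most $z_I(t)+1$ on the segment from $t\in\Omega$ to $b\in B_I$. Let $g=e^{-z_I}|\omega|$, extended by zero outside $\Omega$. We obtain
$$e^{-z_I(t)}|T_I\omega(t)|\leqslant CL^{r+1}\int_0^1\int_{|v|\leqslant CL}g(t+sv)\,dv\,ds.$$
By Minkowski's inequality, $T_I$ has norm at most $CL^{2r+1}$ on the forms that are square integrable for $e^{-2z_I}dt$. By \eqref{e-ball} and the Cauchy--Schwarz inequality, $\Av_I$ has norm at most $CL^r$. Smooth forms on $\Omega$ are dense in the maximal domain for the graph norm. Hence $T_I$ preserves this domain, and \eqref{e-poincare} holds on it.

\emph{Step 2.} We now take $\kappa$ into account. Let $T$ and $\Av$ be the operators on $\mathcal H_y(\Omega)$ which act on the coefficient $\omega_I$ by $T_I$ and $\Av_I$. Consider the chain map
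$$\Phi=1-dT-Td=\Av-(\kappa T+T\kappa).$$
Its norm is at most $L^C$. On forms of positive degree in $t$, it lowers this degree by one. On forms of degree zero in $t$, it is equal to $\Av$. Identify $\Lambda$ with the subcomplex of $\mathcal H_y(\Omega)$ where all the $\omega_I$ are constant functions. Then $\Phi^{r+1}$ takes its values in $\Lambda$ and is the identity on $\Lambda$. It is homotopic to the identity through $T(1+\Phi+\dots+\Phi^r)$. So $\mathcal H_y(\Omega)$ is $L^C$-equivalent to $\Lambda$, equipped with the induced norm.

For this norm the $e_I$ are orthogonal, and \eqref{e-ball} gives
$$cL^{-r}e^{-2f_y(I)}\leqslant\int_\Omega|e_I|_t^2\,dt\leqslant CL^re^{-2f_y(I)}.$$
The identity of $\Lambda$ is therefore an $L^C$-equivalence with $\Lambda(f_y)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
The epigraph of $y\mapsto f_y(I)$ is a linear image of the polyhedral cone $\{(z,s):z_j\geqslant0,\ s\geqslant\sum_{i\in I}z_i\}$. So on $\mathcal Y_0$ this function is a maximum of finitely many linear forms. By \eqref{e-stability}, the function $y\mapsto\ell_p(f_y)$ is Lipschitz and homogeneous of degree one on the cone $\mathcal Y_0$.

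The slices correspond to the points of the compact set $\mathcal Y_0\cap\{L=1\}$, which is the image of $\Delta$. Hence the maximum $\ell^*=\max_\Pi\ell_p(\Pi)$ is attained, at some point $y^*$, and
\begin{equation}\label{e-homog}
\ell^*=\max\Bigl\{\frac{\ell_p(f_y)}{L(y)}:\ y\in\mathcal Y_0,\ y\neq0\Bigr\}.
\end{equation}

\emph{Step 1. Upper bound for $F_p$.} Let $\eps\leqslant\eps_0$, and suppose that $N_p(\mathcal H_y,\eps)\neq0$. By Lemma \ref{l-local}(2), $y$ lies in $\mathcal Y_1$. Let $R=L(y)^C$ be as in Proposition \ref{p-reduction}. By Lemma \ref{l-homotopy}, either $\eps>1/(2R)$, or the map $\kappa:\Lambda^{p-1}(f_y)\to\Lambda^p(f_y)$ has a non-zero singular value at most $2R^2\eps$. In the second case we apply Proposition \ref{p-depth} and \eqref{e-homog}. In both cases we get
$$\eps\geqslant L(y)^{-C}e^{-\ell^*L(y)}.$$
Fix $\ell>\ell^*$. The right-hand side is at least $c_\ell\,e^{-\ell L(y)}$, for some $c_\ell>0$. Therefore
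$$L(y)\geqslant S:=\frac1\ell\log\frac{c_\ell}\eps.$$
The volume of $\mathcal Y_0\cap\{L\leqslant s\}$ is proportional to $s^{n-r}$. Proposition \ref{p-plancherel} and Lemma \ref{l-local}(2) now give, for small $\eps$,
$$F_p(\eps)\leqslant C\int_S^{+\infty}s^{n-1}e^{-s}\,ds\leqslant CS^{n-1}e^{-S}.$$
Letting $\ell$ decrease to $\ell^*$, we find
$$\liminf_{\eps\to0}\frac{\log F_p(\eps)}{\log\eps}\geqslant\frac1{\ell^*}.$$
This completes the proof when $\ell^*=0$.

\emph{Step 2. Lower bound for $F_p$.} Suppose that $\ell^*>0$, so that $p\leqslant n$. Fix $0<\ell<\ell^*$, and set $S=\ell^{-1}\log(1/\eps)$. Let $W\subset\mathcal Y$ be the image of $[1,2]^n$; it has positive measure. Every $y\in Sy^*+W$ lies in $\mathcal Y_1$, and satisfies
$$L(y)\leqslant S+2n\qquad\text{and}\qquad\ell_p(f_y)\geqslant S\ell^*-C.$$
By Proposition \ref{p-depth}, $N_p(\Lambda(f_y),Ce^{-S\ell^*})\geqslant1$. For large $S$, Proposition \ref{p-reduction} and Lemma \ref{l-homotopy} yield
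$$N_p(\mathcal H_y,S^Ce^{-S\ell^*})\geqslant1.$$
For large $S$ one also has $S^Ce^{-S\ell^*}\leqslant e^{-S\ell}=\eps$. By Proposition \ref{p-plancherel},
$$F_p(\eps)\geqslant ce^{-S}=c\,\eps^{1/\ell}$$
for all small $\eps$. Letting $\ell$ increase to $\ell^*$, we find
$$\limsup_{\eps\to0}\frac{\log F_p(\eps)}{\log\eps}\leqslant\frac1{\ell^*}.$$
The theorem is proved. \qed

\section{Mapping tori}\label{s-tori}

We specialize to $r=1$. The subspace $E$ is then spanned by $\lambda=(\lambda_1,\dots,\lambda_n)$, and the slices are segments.

\subsection{The depth of a segment}
For $y\in\mathcal Y_0$, write $(y+E)\cap[0,+\infty)^n=[z^+,z^-]$, with $z^--z^+=\tau\lambda$ and $\tau\geqslant0$. A segment of this form, contained in $[0,+\infty)^n$, is the full intersection with a line if and only if
\begin{equation}\label{e-ends}
z^+_a=z^-_b=0\quad\text{for some indices $a,b$ with }\lambda_a>0>\lambda_b.
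\end{equation}
Set $w_i=\max(z_i^+,z_i^-)$. Since $L(y)=\sum z_i^+=\sum z_i^-$, we have
\begin{equation}\label{e-size}
w_i\geqslant\tau|\lambda_i|\qquad\text{and}\qquad2L(y)=\sum_i\bigl(2w_i-\tau|\lambda_i|\bigr).
\end{equation}

\begin{lemma}\label{l-segment}
One has $\ell_2(f_y)=\min_iw_i$.
\end{lemma}

\begin{proof}
An affine function on a segment is minimal at an endpoint. So for $s>0$, the complex $K_s=\{I:f_y(I)<s\}$ is the union of the two complexes
$$K_s^\pm=\Bigl\{I:\sum_{i\in I}z_i^\pm<s\Bigr\}.$$
By \eqref{e-ends}, they are cones, with apexes $a$ and $b$. They have a common vertex if and only if $s>\min_iw_i$, and in that case $K_s$ is connected. For $0<s\leqslant\min_iw_i$, the complex $K_s$ has exactly two components, one containing $a$ and the other one containing $b$. Hence $\widetilde H^0(K_{s+\ell})\to\widetilde H^0(K_s)$ is non-zero precisely when $s+\ell\leqslant\min_iw_i$.
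\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Set
$$G(\theta)=\frac12\sum_i\bigl(2\max(1,\theta|\lambda_i|)-\theta|\lambda_i|\bigr)=\frac n2+\frac12\sum_i\bigl|\,\theta|\lambda_i|-1\bigr|.$$
By Theorem \ref{thmA} and \eqref{e-homog}, $\alpha_2$ is the infimum of $L(y)/\ell_2(f_y)$ over the $y\in\mathcal Y_0$ with $\ell_2(f_y)>0$.

Take such a $y$, and rescale it so that $\ell_2(f_y)=1$. By Lemma \ref{l-segment}, all the $w_i$ are at least $1$. By \eqref{e-ends} one has $w_a=\tau\lambda_a$ and $w_b=-\tau\lambda_b$, hence $\tau\geqslant1/m$. Moreover \eqref{e-size} gives $L(y)\geqslant G(\tau)$. Therefore $\alpha_2\geqslant\min_{\theta\geqslant1/m}G(\theta)$.

Conversely, let $\theta\geqslant1/m$. Set $w_i=\max(1,\theta|\lambda_i|)$, and
$$z_i^+=w_i-\theta\max(\lambda_i,0),\qquad z_i^-=w_i-\theta\max(-\lambda_i,0).$$
These points lie in $[0,+\infty)^n$, and they satisfy $z^--z^+=\theta\lambda$ and $\max(z_i^+,z_i^-)=w_i$. Condition \eqref{e-ends} holds, with $\lambda_a$ maximal and $\lambda_b$ minimal. Let $y$ be the class of $z^+$. Then $\ell_2(f_y)\geqslant1$ by Lemma \ref{l-segment}, and $L(y)=G(\theta)$ by \eqref{e-size}. So $\alpha_2\leqslant G(\theta)$. \qed

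\subsection{Proof of Corollary \ref{corC}}
The matrices
$$A_1=\begin{pmatrix}2&1\\1&1\end{pmatrix}\qquad\text{and}\qquad A_2=\begin{pmatrix}3&2\\1&1\end{pmatrix}$$
have eigenvalues $\mu_1^{\pm1}$ and $\mu_2^{\pm1}$, where $\mu_1=(3+\sqrt5)/2$ and $\mu_2=2+\sqrt3$. Let $j,k$ be positive integers such that $\sigma_1=j\log\mu_1$ is at most $\sigma_2=k\log\mu_2$. For $n\geqslant4$, consider
$$A=A_1^j\oplus A_2^k\oplus\mathrm{Id}_{n-4}\in\mathrm{SL}_n(\Z).$$
Its mapping torus is a closed aspherical manifold of dimension $n+1$. Here $m=\sigma_2$, and
$$G(\theta)=n-2+|\theta\sigma_1-1|+|\theta\sigma_2-1|.$$
This function is non-decreasing for $\theta\geqslant1/\sigma_2$. By Theorem \ref{thmB},
$$\alpha_2=n-1-\frac jk\cdot\frac{\log\mu_1}{\log\mu_2}.$$
The positive powers of $\mu_1$ are irrational elements of $\mathbf Q(\sqrt5)$, so none of them lies in $\mathbf Q(\sqrt3)$. Thus $\log\mu_1/\log\mu_2$ is irrational. By the Gelfond--Schneider theorem, an irrational quotient of logarithms of algebraic numbers is transcendental. Hence $\alpha_2$ is transcendental. For $n=4$, these values are dense in $[2,3]$ as $j/k$ varies. \qed

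\section{An invariant equal to zero}\label{s-zero}

We prove Theorem \ref{thmD}, using the cellular definition of the invariants.

\subsection{Spectral density functions}
Let $T$ be a homomorphism between finitely generated free $\Z\Gamma$-modules. We denote by the same letter its extension to the $\ell^2$-completions. Let $F(T,\eps)$ be the $\Gamma$-trace of the spectral projection of $T^*T$ for $[0,\eps^2]$, and set
$$\alpha(T)=\liminf_{\eps\to0}\frac{\log\bigl(F(T,\eps)-F(T,0)\bigr)}{\log\eps}.$$
The invariant $\alpha_p$ of a finite complex is $\alpha(\partial_p)$, where $\partial_p$ is the $p$-th cellular boundary map of its universal cover. It depends only on the $\Z\Gamma$-chain homotopy type. In particular $\alpha_p(\Gamma)$ can be computed from any finite free resolution of $\Z$.

The function $F(T,\cdot)$ is unchanged by induction to a larger group. Moreover, by \cite[Lemma 2.13]{Lu},
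\begin{align}
F(T,\eps)&\leqslant F(TT',\|T'\|\eps)\quad\text{if $T'$ has dense image},\label{e-F1}\\
F(TT',\eps^2)&\leqslant F(T,\eps)+F(T',\eps).\label{e-F2}
\end{align}
We rely on the following result.

\begin{theorem}[Kotowski--Vir\'ag \cite{KV}]\label{t-KV}
There are a lattice $Q=\Z^2\rtimes\Z$ of $\mathrm{Sol}$ and an element $B\in\Z Q$ such that $\alpha(B)=0$.
\end{theorem}

\subsection{The group}
Let $M$ be the closed aspherical $3$-manifold with fundamental group $Q$. Attach a $5$-cell to $M\vee S^4$ along $B\in\Z Q=\pi_4(M\vee S^4)$. The resulting complex has $\partial_5=B$, hence $\alpha_5=0$. Replace it by a homotopy equivalent finite simplicial complex, and let $\Sigma$ be the barycentric subdivision of its universal cover. Then $\Sigma$ is a flag complex. The group $Q$ permutes its simplices freely, with finitely many orbits, and preserves the natural order of the vertices of each simplex. By homotopy invariance,
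$$\alpha(\partial_5^\Sigma)=0.$$

Let $A_\Sigma$ be the right-angled Artin group of $\Sigma$. It has one generator $a_v$ for each vertex $v$, and two generators commute when the vertices are adjacent. The group $Q$ permutes the generators, and we set
$$\Gamma=A_\Sigma\rtimes Q.$$

The Salvetti complex of $A_\Sigma$ has one vertex, and one cube of dimension $k+1$ for each $k$-simplex of $\Sigma$. Its universal cover $Z$ is contractible because $\Sigma$ is flag \cite{CD}; the case of an infinite $\Sigma$ follows by exhausting it by finite full subcomplexes. The group $\Gamma$ acts on $Z$. The vertices form the orbit $\Gamma/Q$, and the other cells are permuted freely, with finitely many orbits. All the stabilizers have a finite classifying space, so $\Gamma$ has one too \cite[\S7.3]{Ge}.

For $k\geqslant0$ one has $C_{k+1}(Z)=\Z\Gamma\otimes_{\Z Q}C_k(\Sigma)$. If $k\geqslant1$, and if $\sigma=(v_0,\dots,v_k)$ has faces $\sigma_0,\dots,\sigma_k$, then
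\begin{equation}\label{e-salvetti}
\partial^Z_{k+1}(1\otimes\sigma)=\sum_{i=0}^k(-1)^i(a_{v_i}-1)\otimes\sigma_i.
\end{equation}

\begin{lemma}\label{l-cone}
One has $\alpha_6(\Gamma)=\alpha(\partial_6^Z)$.
\end{lemma}

\begin{proof}
The modules $C_{k+1}(Z)$, $k\geqslant0$, form a finite free resolution of the kernel of the augmentation $\Z[\Gamma/Q]\to\Z$. The complex $\Z\Gamma\otimes_{\Z Q}C_*(\widetilde M)$ is a finite free resolution of $\Z[\Gamma/Q]$, and it vanishes in degrees above $3$. Lift the inclusion of the kernel to a chain map between these resolutions. Its mapping cone is a finite free resolution of $\Z$, whose sixth differential is $\pm\partial_6^Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
Define a $\Z\Gamma$-linear endomorphism $D_k$ of $\Z\Gamma\otimes_{\Z Q}C_k(\Sigma)$ by
$$D_k(1\otimes\sigma)=\prod_{v\in\sigma}(a_v-1)\otimes\sigma.$$
It is well defined, since $qa_vq^{-1}=a_{qv}$ for $q\in Q$. In a basis of representatives of the orbits of simplices, $D_k$ is diagonal. The $a_v$ with $v\in\sigma$ generate a subgroup $\Z^{k+1}$. So each diagonal entry is induced from the multiplication by $\prod_i(\zeta_i-1)$ on $L^2$ of the torus $\{|\zeta_0|=\dots=|\zeta_k|=1\}$. It follows that $D_k$ is injective with dense image on the $\ell^2$-completion, and that
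\begin{equation}\label{e-D}
F(D_k,\eps)\leqslant C\eps^{1/(k+1)}.
\end{equation}

Set $T=\partial_6^Z$ and $P=1\otimes\partial_5^\Sigma$. By invariance under induction, $\alpha(P)=0$. The generators attached to a simplex commute, so \eqref{e-salvetti} gives
$$D_4T=PD_5.$$
In particular $D_5$ injects $\Ker T$ into $\Ker P$, hence $F(T,0)\leqslant F(P,0)$. Let $\eta=(\|D_5\|\eps)^{1/2}$. By \eqref{e-F1} and \eqref{e-F2},
$$F(P,\eps)\leqslant F(PD_5,\eta^2)=F(D_4T,\eta^2)\leqslant F(D_4,\eta)+F(T,\eta).$$
Together with \eqref{e-D}, this yields
$$F(P,\eps)-F(P,0)\leqslant C\eta^{1/5}+F(T,\eta)-F(T,0).$$
If $\alpha(T)$ were positive, the right-hand side would be bounded by a positive power of $\eps$ for small $\eps$, contradicting $\alpha(P)=0$. So $\alpha(T)=0$, and $\alpha_6(\Gamma)=0$ by Lemma \ref{l-cone}.

Finally, embed a finite simplicial classifying space of $\Gamma$ in a Euclidean space. A regular neighborhood is a compact aspherical manifold with boundary, and it has the same invariants. \qed

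\end{document}
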